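# Mehrotra's algorithm and other infeasible interior point methods can take exponentially many iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential iteration lower bounds for infeasible interior point methods (IPMs) on strictly feasible linear programs of polynomial encoding length. The first bound covers methods that keep complementarity under control. These include methods that reduce infeasibility at the rate of the barrier parameter, a design known to give bounded Lagrange multipliers. On a program with $m$ constraints and data in $\{0,\pm1,\pm2,\pm4\}$, such methods need $2^{\Omega(m)}$ iterations to bring the primal residual below $1/4$. This holds for every starting point in an exponentially large box, which contains Mehrotra's starting point.

The second bound covers the textbook form of Mehrotra's predictor-corrector algorithm, which has no safeguard and may increase complementarity freely. Run from its own starting point with a fixed step fraction, it can need $2^{\Omega(m)}$ iterations to reduce its residuals by a factor of four. Hence it is not a polynomial-time algorithm.

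## 1 Introduction

This paper studies the number of iterations that infeasible IPMs need on the linear program
$$\text{minimize } g^Tx\quad\text{subject to}\quad Mx+s=p,\quad s\ge0, \tag{1}$$
where $M\in\mathbb R^{m\times n}$ has full column rank. The dual problem minimizes $p^Ty$ subject to $M^Ty=-g$, $y\ge0$. We write $r_P=Mx+s-p$, $r_D=g+M^Ty$ and $\mu=s^Ty/m$, and $e$ for the vector of ones.

Infeasible IPMs keep $s,y>0$ and move along solutions of
$$M\Delta x+\Delta s=-r_P,\qquad M^T\Delta y=-r_D,\qquad y_i\Delta s_i+s_i\Delta y_i=h_i\quad\text{for all }i, \tag{2}$$
possibly with the first two right-hand sides damped. Whatever the choice of $h$, their iterates satisfy
$$r_P^k=\theta_P^k r_P^0,\qquad r_D^k=\theta_D^k r_D^0,\qquad \theta_P^k,\theta_D^k\in[0,1]. \tag{3}$$

Mizuno, Todd and Ye [13] showed that the multipliers stay bounded if infeasibility and $\mu$ fall at the same rate. Haeser, Hinder and Ye [7] extended this to convex and nonconvex problems and proposed it as a design principle. These results describe where the iterates end up. We ask how long they take to get there.

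Kojima, Megiddo and Mizuno [9] proved global convergence of an infeasible IPM. The polynomial bounds of Zhang [22], Mizuno [12] and Potra [16] use a starting point that dominates an optimal solution or is nearly feasible. The homogeneous algorithm [21] needs no such assumption, but it solves a different problem. Implementations that work directly with (1) commonly use the following method of Mehrotra [11], stated as in [15, Section 14.2 and Algorithm 14.3] with a fixed step fraction $\gamma\in(0,1)$.

**Mehrotra's starting point.** Let $(\tilde x,\tilde s)$ minimize $\|s\|_2$ subject to $Mx+s=p$, and let $\tilde y$ minimize $\|y\|_2$ subject to $M^Ty=-g$. Put $\hat s=\tilde s+\max\{0,-\frac32\min_i\tilde s_i\}e$, and define $\hat y$ likewise. Then
$$x^0=\tilde x,\qquad s^0=\hat s+\frac{\hat s^T\hat y}{2e^T\hat y}\,e,\qquad y^0=\hat y+\frac{\hat s^T\hat y}{2e^T\hat s}\,e .$$

**Mehrotra's iteration.**

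1. Solve (2) with $h_i=-s_iy_i$ to obtain the predictor $(\Delta x^a,\Delta s^a,\Delta y^a)$.
2. Take the largest primal and dual step lengths in $[0,1]$ that keep $s$ and $y$ nonnegative along the predictor. Let $\mu^a$ be the resulting value of $\mu$, and set $\sigma=(\mu^a/\mu)^3$.
3. Solve (2) at the current point with $h_i=\sigma\mu-s_iy_i-\Delta s_i^a\Delta y_i^a$.
4. Update $(x,s)$ and $y$ separately, each with step length $\min\{1,\gamma\alpha_{\max}\}$, where $\alpha_{\max}$ is its step to the boundary.

Polynomial bounds are known for modified versions of this algorithm [17, 23]. Cartis [5] proved that a related corrector method can fail to converge, and Salahi, Peng and Terlaky [17] exhibited very short steps for a feasible variant confined to a neighborhood. For the algorithm itself, numerical failures have been reported and no convergence proof is known [19]. We know of no earlier proof of a superpolynomial lower bound for it.

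Known lower bounds for path-following methods are of a different kind. Those of [6, 18] are polynomial in the number of constraints. Those of Allamigeon, Benchimol, Gaubert and Joswig [1], extended in [3], are exponential in the dimension but require data with exponentially many bits. They rule out strong polynomiality of methods that are polynomial in the encoding length. The bounds below are superpolynomial in the encoding length itself.

### 1.1 Summary of contributions

(a) Under (3) and a mild condition on the steps, a method started at a point of moderate size must take exponentially many iterations or increase complementarity exponentially (Theorem 1 and Corollary 1). No neighborhood of the central path is assumed, and the rates $\theta_P^k,\theta_D^k$ are arbitrary.

(b) Mehrotra's algorithm can increase complementarity exponentially, so (a) does not settle its complexity. We prove that it too can take exponentially many iterations (Theorem 2).

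Both constructions use repeated folding. This device goes back to the cubes of Klee and Minty [8] and Murty [14] and to the approximation of Ben-Tal and Nemirovski [4]. The folded parabola of Section 2 is a form of Yarotsky's sawtooth approximation [20]. Counting the straight pieces needed to follow a curve is the approach of [1, 2]. Closeness of interior trajectories to simplex paths was studied by Megiddo and Shub [10].

Section 1.2 illustrates the mechanism. Section 2 proves (a), Section 3 proves (b), and Section 4 discusses the scope of the results.

### 1.2 A simple example of the mechanism

Consider the constraints $x_j\ge|2x_{j-1}-1|$ for $j=1,\dots,J$. When they are tight, $x_J$ is a sawtooth function of $x_0\in[0,1]$ with $2^J$ pieces. A step of length $\alpha$ along (2) satisfies $y_is_i^++s_iy_i^+=2s_iy_i+\alpha h_i$. If the right-hand side is small, constraints with large multipliers stay nearly tight, so the step covers at most about one piece.

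Mehrotra's corrector can escape by enlarging the products $s_iy_i$, but only where the predictor is large. The predictor can be misled. If a slack is forced to move with $\Delta s=-us$, then
$$\Delta y^a=(u-1)y,\qquad \Delta y=(u^2-1)y+\sigma\mu/s .$$
Take four such constraints with rates $u/r$ for $r=1,\dots,4$. Choose coefficients with $a_ry_r=A_r$, where $A=(1,-6,9,-4)$ satisfies
$$\sum_r rA_r=\sum_r A_r=\sum_r A_r/r=0,\qquad \sum_r A_r/r^2=\tfrac14 . \tag{4}$$
Then $W=\sum_r a_ry_r$ does not move along the predictor. Along the final direction it moves at rate $u^2/4$, apart from the centering term. In Section 3, $W$ acts as a force that pushes $x_0$ along the sawtooth.

## 2 A lower bound under bounded complementarity

**Notation.** Fix an integer $d\ge17$ and put $K=2^d$, $J=3d$, $H=7d$. Symbols introduced in Sections 2 and 3 are local to their section.

We define (1) through its dual. The coordinates of $y$ are $y_o$ and the capital letters below, and $M^Ty=-g$ is the system
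$$\begin{aligned}
&y_o+T_0=1, && T_j=2T_{j-1} &&(1\le j\le H),\\
&F_0=T_H-U_J, && F_j^\pm=U_j\pm(2U_{j-1}-T_H) &&(1\le j\le J),\\
&V_J=T_H, && 4V_{j-1}=V_j+4U_{j-1}-T_H &&(1\le j\le J),\\
&P_j=2P_{j-1}, && Q_j=2Q_{j-1} &&(1\le j\le 2J).
\end{aligned} \tag{5}$$
Here $P_0$ stands for $U_0$ and $Q_0$ for $V_0$. Set $p^Ty=Q_{2J}-2P_{2J}$. Then $m=31d+5\le K$. Each equation introduces a new variable, so $M$ has full column rank.

Let $q$ be the unit vector of the coordinate $y_o$, so that $M^Tq=-g$. For $\xi=(t,U_0,\dots,U_J)$, let $Y(\xi)$ be the vector with these $U_j$, with $T_H=t$ and with $y_o=0$ that solves all equations of (5) except the first. Then
$$\ker M^T=\{Y(\xi)-K^{-7}tq\}.$$

Let $C$ be the cone of those $\xi$ for which all $F$-coordinates of $Y(\xi)$ are nonnegative, and let $C_1$ be its section $t=1$. On $C_1$, downward induction and the identity
$$V_{j-1}-U_{j-1}^2=\tfrac14\big(V_j-(2U_{j-1}-1)^2\big)$$
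give $0\le U_j\le1$ and $U_j^2\le V_j\le1$. Thus $Y(\xi)\ge0$ on $C_1$, and its coordinates other than the $P_j$ and $Q_j$ are at most $2$. For $z\in[0,1]$, the point $\xi(z)\in C_1$ with $U_0=z$ and $U_j=|2U_{j-1}-1|$ has $V_0\le z^2+K^{-6}$.

At $\xi^\circ=(1,\frac12,\dots,\frac12)$ all $F$-coordinates equal $\frac12$, and $\frac12q+\frac12K^7Y(\xi^\circ)$ is strictly dual feasible. The dual feasible set is bounded, so the primal is strictly feasible by Gordan's theorem.

For $w\in\mathbb R^m$ put $\beta(w)=\sum_{j=1}^{2J}2^jw_{P_j}$ and $\kappa(w)=\sum_{j=1}^{2J}2^jw_{Q_j}$. Call $(s,w)$ *admissible* if
$$s\ge0,\qquad s-w\in\operatorname{range}M,\qquad \|w\|_\infty\le K,\qquad \kappa(w)\ge K^5 .$$
Its *position* $\pi(w)$ is the minimizer of $\beta z+\kappa z^2$ over $z\in[0,1]$.

**Lemma 1.** *Let $(s,w)$ be admissible, and put $\varphi(\xi)=s^TY(\xi)$ and $\pi=\pi(w)$. Then:*

1. *$\varphi(\xi)\ge K^5(U_0-\pi)^2-5K^2$ on $C_1$;*
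2. *$\varphi$ varies by at most $5K^7$ on $C_1$;*
3. *if $\pi\ge\frac14$, then $s_o\ge K^{11}$.*

*Proof.* Since $s-w$ is orthogonal to $\ker M^T$, on $C_1$ we have
$$\varphi(\xi)=\varphi_0+\beta U_0+\kappa V_0+E(\xi),\qquad \varphi_0=K^{-7}(s_o-w_o),\qquad |E|\le2mK\le2K^2 .$$
Also $|\beta|,\kappa\le2K^7$, which gives the second claim. Next,
$$0\le\varphi(\xi(\pi))\le\varphi_0+\beta\pi+\kappa\pi^2+3K^2 . \tag{6}$$
The first claim follows from (6), from $V_0\ge U_0^2$, and from $\beta z+\kappa z^2\ge\beta\pi+\kappa\pi^2+\kappa(z-\pi)^2$ on $[0,1]$. If $\pi\ge\frac14$, then $\beta+2\kappa\pi\le0$. So (6) gives $\varphi_0\ge K^5/16-3K^2$, and the third claim follows. ∎

The next lemma says that one multiplier vector cannot be nearly complementary to slacks in two distant positions.

**Lemma 2.** *Let $(s,w)$ and $(s',w')$ be admissible with $\pi(w')\ge\frac14$. Suppose that:*

1. *$y\ge0$ and $y-b\in\ker M^T$ for some $b$ with $0\le b\le Ke$ and $b_o\ge1/K$;*
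2. *$y^Ts\le K^8$ and $y^Ts'\le K^8$.*

*Then $|\pi(w)-\pi(w')|\le11K^{-3/2}$.*

*Proof.* Write $y=b+Y(\xi)-K^{-7}tq$. Lemma 1 applied to $s'$ gives $y_o\le K^{-3}$, so $t=K^7(b_o-y_o)\ge K^6/2$. The $F$-coordinates of $Y(\xi)$ are at least $-K$. Hence $\hat\xi=(\xi+2K\xi^\circ)/(t+2K)$ lies in $C_1$.

With $\varphi$ as in Lemma 1, we have $\varphi(\xi)=\sum_{i\ne o}s_i(y_i-b_i)\le K^8$. Therefore
$$t\varphi(\hat\xi)=\varphi(\xi)+2K\big(\varphi(\xi^\circ)-\varphi(\hat\xi)\big)\le11K^8 .$$
So $\varphi(\hat\xi)\le22K^2$, and Lemma 1 gives $(\hat U_0-\pi(w))^2\le27K^{-3}$. The same bound holds for $\pi(w')$, and $2\sqrt{27}<11$. ∎

**Theorem 1.** *For the program defined by (5), let $(x^k,s^k,y^k)$, $k=0,\dots,N$, be points with $s^k,y^k\ge0$ such that:*

1. *all entries of $s^0$ and $y^0$ lie in $[1/K,K]$;*
2. *(3) holds for all $k$;*
3. *$(y^k)^Ts^k\le K^8$ for all $k$;*
4. *$\min\{(y^k)^Ts^{k+1},(y^{k+1})^Ts^k\}\le K^8$ for all $k<N$.*

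*If $\|r_P^N\|_\infty\le\frac14$, then $N>K=2^{(m-5)/31}$.*

*Proof.* Put $w^k=(1-\theta_P^k)p+\theta_P^ks^0$ and $b^k=(1-\theta_D^k)q+\theta_D^ky^0$. By assumptions 1 and 2, $(s^k,w^k)$ is admissible, and $(y^k,b^k)$ satisfies the first hypothesis of Lemma 2. We may take $\theta_P^0=1$. Then $w^0>0$, so $\pi(w^0)=0$.

Append the admissible pair $(s^N,w^{N+1})$ with $w^{N+1}=p+r_P^N$. It has $\beta\le-\frac32K^6$ and $\frac12K^6\le\kappa\le\frac32K^6$, so its position is at least $\frac12$.

By assumptions 3 and 4, any two consecutive pairs share a multiplier vector as in Lemma 2. So $\max\{\pi(w^k),\frac14\}$ rises by at most $11K^{-3/2}$ at a time. Hence $N+1\ge K^{3/2}/44>K+1$. ∎

**Corollary 1.** *Start a method at a point as in assumption 1 of Theorem 1, or at Mehrotra's starting point. Suppose it maintains (3) and $\mu^k\le K\mu^0$, and each step is of one of two types:*

- *it uses primal and dual step lengths in $[0,1]$ along a direction with $y_i\Delta s_i+s_i\Delta y_i=\tau-s_iy_i$ for some target $\tau\le K\mu^0$;*
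- *it is arbitrary, but satisfies $s^{k+1}\ge s^k/K$ or $y^{k+1}\ge y^k/K$.*

*Then $\|r_P^k\|_\infty>\frac14$ for all $k\le K$.*

*Proof.* We first check that Mehrotra's point satisfies assumption 1. We have $\|\tilde y\|_2\le\|q\|_2=1$ and $\|\tilde s\|_2\le\|p\|_2=\sqrt5$. The dual feasible point $y^*=K^7Y(\xi(1))$ has $\|y^*\|_1\le5K^{13}$ and
$$\tilde s^T(y^*-q)=p^T(y^*-q)=-K^{13}.$$
Thus $\min_i\tilde s_i\le-\frac16$, and $\frac1{12}e\le\hat s\le6e$. Also $0\le\hat y\le\frac52e$, and $e^T\hat y\ge1$ by the first equation of (5). So all entries of $s^0$ and $y^0$ lie in $[1/(144m),9]\subseteq[1/K,K]$.

For either start, $(y^k)^Ts^k\le K\cdot mK^2\le K^4$. A step of the first type has $\min\{y^T\Delta s,s^T\Delta y\}\le K^4$, which gives assumption 4. For a step of the second type, one of the two products in assumption 4 is at most $K(y^{k+1})^Ts^{k+1}\le K^5$. ∎

Corollary 1 applies to the equal-rate scheme described by equations (2) and (3) of [7]. It also applies to variants with any number of correctors, provided they maintain (3), use a fraction-to-boundary rule and do not let $\mu$ increase.

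## 3 When complementarity may grow: Mehrotra's algorithm

**Notation.** Fix a rational $\gamma\in(0,1)$, and put $c=1-\gamma$ and $\varepsilon=c/25$. For a large integer $J$ define
$$T=J^2,\qquad U=c^{-T},\qquad S=\lceil U^{1-\varepsilon}\rceil,\qquad \nu=S^2\Big/\prod_{i=1}^{T-1}\frac{\gamma c^{1-i}}2 .$$
The symbols $O$, $\Theta$ and $o$ refer to $J\to\infty$, with constants depending only on $\gamma$. We write $a\lesssim b$ or $a=\tilde O(b)$ if $|a|\le2^{O(J)}b$, and $a\asymp b$ if $a,b>0$ and $a\lesssim b\lesssim a$.

Every fixed positive power of $U$ eventually exceeds these hidden factors. The number $\nu=2^{-\Theta(T^2)}$ is eventually smaller than every fixed power of $1/U$. We write $w_i=s_iy_i$, and a superscript $+$ marks the value after a step.

### 3.1 The linear program and its starting point

For $0\le k\le T$ and $r=1,\dots,4$, put
$$t_k=c^{k-T},\qquad \eta_{r,k}=\frac{t_k}{t_k+r-1},\qquad \pi_{r,k}=\prod_{i=0}^{k-1}\eta_{r,i}^2,\qquad a_r=\frac{A_r}{\pi_{r,T}},$$
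with $A$ as in (4). Both $\eta_{r,k}$ and $\pi_{r,k}$ are $1-O(1/t_k)$ and are bounded below by a positive constant.

The variables are $x=(x_0,\dots,x_J)$ and a scalar $z$. The *core* rows are
$$\psi_0(x)=x_0,\qquad \psi_{j\pm}(x)=x_j\mp(2x_{j-1}-1)\quad(1\le j\le J).$$
We call $j$ the *level* of a row. At $\bar x=(0,1,\dots,1)$ exactly one row of each level vanishes, and the others equal $2$.

Let $\bar g_j=6^{J-j}$. On the core rows, let $\bar y$ be the solution of $\sum_i\bar y_i\nabla\psi_i=\bar g$ supported on the vanishing rows. Back substitution shows that these $J+1$ entries are at least $1$.

We add four *driver* rows, and two rows $E$ and $F$ that control the least-squares problems. Throughout, $\bar s_i=\psi_i(\bar x)$.

| row $i$ | $\psi_i(x)$ | $\bar y_i$ | $\omega_i$ |
|---|---|---|---|
| core | as above | as above | $1$ |
| $r=1,\dots,4$ | $-SU/2+(r-1)S+a_rx_0$ | $\omega_r^2$ | $2\nu^2/(3SU)$ |
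| $F$ | $0$ | $1$ | $\nu$ |
| $E$ | $1-\nu^2\sum_{i\ne E}\omega_i^2\bar s_i(\psi_i(x)-\bar s_i)$ | $-\sum_r\bar s_r\bar y_r$ | $1/\nu$ |

The core rows together with $E$ and $F$ are called *light*. With $\varphi_i(x,z)=\psi_i(x)+\nu^2\omega_i^{-2}\bar y_iz$, the *base program* is
$$\text{minimize }\sum_i\bar y_i\varphi_i(x,z)\quad\text{subject to}\quad\omega_i\varphi_i(x,z)\ge0\ \text{ for all }i. \tag{7}$$
Its constraint matrix $M$ has $2J+7$ rows and full column rank.

Let $M'$ be a basis matrix of $\ker M^T$ obtained by Gaussian elimination. The *mirror program* is (1) with matrix $M'$, right-hand side $(\bar y_i/\omega_i)_i$ and objective vector $-M'^T(\omega_i\bar s_i)_i$. Our instance $\mathcal P_J$ is the direct sum of the two programs. It has $m=4J+14$ constraints and rational data of encoding length polynomial in $J$.

**Lemma 3.** *$\mathcal P_J$ and its dual are strictly feasible. On its base block, Mehrotra's algorithm uses one common step length for $s$ and $y$ in each of steps 2 and 4, determined by all entries of that block. After dividing $s_i$ by $\omega_i$ and multiplying $y_i$ by $\omega_i$, it starts at*
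$$(x,z)=(\bar x,0),\qquad s_i=\bar s_i+\delta/\omega_i,\qquad y_i=\bar y_i+\delta\omega_i,\qquad \delta=\nu^2\big(1-O(J\nu^3)\big).$$

*Proof.* The definition of row $E$ gives $\bar s^T\bar y=0$ and $\sum_i\omega_i^2\bar s_i\nabla\varphi_i=0$. So the slack vector $(\omega_i\bar s_i)$ is orthogonal to $\operatorname{range}M$ and has least norm. The vector $(\bar y_i/\omega_i)$ solves the dual equations and is a multiple of the $z$-column of $M$. So it has least norm too.

The point $(\bar x,z)$ is strictly feasible for large $z$. The vector $(\bar y_i/\omega_i+\tau\omega_i\bar s_i)$ is strictly dual feasible for small $\tau>0$. The mirror program exchanges the affine space of slacks with the affine space of multipliers, so it is also strictly primal and dual feasible.

The first two equations of (2) say only that $s+\Delta s$ and $y+\Delta y$ lie in these affine spaces. All other rules of the algorithm are symmetric in $s$ and $y$. By induction, the pair $(s,y)$ of the mirror block always equals the pair $(y,s)$ of the base block. This gives the claim on step lengths. The values of $\mu$ and $\sigma$ equal those of the base block.

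In $\mathcal P_J$, the vectors $\tilde s$ and $\tilde y$ are orthogonal. Both have least entry $\omega_1\bar s_1=-\nu^2/3$, and they have the same sum $\Sigma\ge1/\nu$. The first shift is $\delta'=\nu^2/2$. The second is $(2\delta'\Sigma+m\delta'^2)/(2\Sigma+2m\delta')$. Their sum is the stated $\delta$. ∎

From now on we use the base block in the rescaled variables. Rescaling changes neither the products $w_i$ nor the step lengths. The iterates satisfy
$$s_i=\varphi_i(x,z)+\theta\delta/\omega_i,\qquad \sum_i(y_i-\bar y_i-\theta\delta\omega_i)\nabla\varphi_i=0, \tag{8}$$
where $\theta^0=1$ and $\theta^+=(1-\alpha)\theta$. Put
$$\varrho=\theta\delta/\omega_1=\tfrac32\theta SU(1+O(\nu)),\qquad W=\sum_ra_ry_r,\qquad D=\sum_ra_r^2y_r/s_r .$$

Call a solution of (8) *bounded* if $0\le\theta\le1$ and $0<s_i,y_i\le U^{10}$ for all $i$. At a bounded point,
$$\begin{gathered}
s_i=\psi_i(x)+O(\nu)\ \ (i\text{ core}),\qquad s_r=\psi_r(x)+\varrho+O(\nu),\qquad s_E,\,y_F=1+O(\nu),\\
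\sum_{i\text{ core}}y_i\nabla\psi_i+W\nabla\psi_0=\bar g+O(\nu).
\end{gathered} \tag{9}$$
Indeed, $s_F$ and the core slacks bound $z$ and $x$, and every omitted term is at most $\nu^2U^{O(1)}$.

### 3.2 Estimates for one iteration

Fix a row and drop its index. Put $\lambda=y/(s+y)$, $\hat h=h/(s+y)$, $\chi=\Delta y-\Delta s$ and $\zeta=\alpha\chi/(s+y)$. The last equation of (2) gives
$$\begin{gathered}
\Delta s=\hat h-(1-\lambda)\chi,\qquad \Delta y=\hat h+\lambda\chi,\\
s^+=(1-\zeta)s+\alpha\hat h,\qquad y^+=(1+\zeta)y+\alpha\hat h.
\end{gathered} \tag{10}$$

**Lemma 4.** *In every iteration $\sigma\le1$. Along the final direction, for any $\alpha\ge0$,*
$$s^+/s\ge1-\zeta-\tfrac54\alpha,\qquad y^+/y\ge1+\zeta-\tfrac54\alpha,\qquad w^+\le w+\alpha|\hat h|\,|s^++y^+| .$$
*For the step actually taken, $w^+\ge c\alpha\sigma\mu/2$.*

*Proof.* The relative changes $\Delta s^a/s$ and $\Delta y^a/y$ sum to $-1$. By the AM–GM inequality, no product increases in the predictor step, and $\Delta s^a\Delta y^a\le w/4$. Thus $\sigma\le1$ and $h\ge\sigma\mu-\frac54w$.

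The two ratio bounds now follow from (10). So does the identity $w^+=(1-\zeta^2)w+\alpha\hat h(s^++y^+)-(\alpha\hat h)^2$, which gives the third bound. For the step taken, both ratios are at least $c$, and their sum is $2+\alpha h/w\ge\alpha\sigma\mu/w$. ∎

Call a bounded point *regular* if $x_0\le\frac14$, all $s_r\ge1$, and all light products are at most $U^{-\varepsilon}$.

**Lemma 5.** *At every bounded point, $W\le2\cdot6^J$. At a regular point:*

1. *each level $j\ge1$ has a row with multiplier at least $\frac15$. Choose one, call it* main, *and call the other $J+1$ core rows* secondary;
2. *at most one secondary row has slack below $2^{-J-2}$;*
3. *if another bounded point $x'$ has slacks $\lesssim U^{-\varepsilon}$ in the same main rows, then $|x_0'-x_0|\le2^{1-J}$.*

*Proof.* By (9),
$$y_{j+}+y_{j-}=\bar g_j+2\big(y_{(j+1)+}-y_{(j+1)-}\big)+O(\nu).$$
For $j=J$ the bracket is absent, and for $j=0$ the left side is $y_0+W$. By downward induction, the left side lies in $[\bar g_j/2,3\bar g_j/2]$ up to $\tilde O(\nu)$. This gives the bound on $W$ and claim 1.

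Let $b_j=\pm1$ be the sign of the main row of level $j$. Its slack is at most $5U^{-\varepsilon}$, so
$$x_j=b_j(2x_{j-1}-1)+\tilde O(U^{-\varepsilon}). \tag{11}$$
Positivity of the slacks gives $x_0\ge-O(\nu)$ and $x_j\ge|2x_{j-1}-1|-O(\nu)$.

Up to $\tilde O(U^{-\varepsilon})$, the secondary slack is $x_0$ at level $0$ and $2x_j$ at level $j\ge1$. Suppose it is below $2^{-J-2}$ at level $j$. Then $x_i\ge1-2^{i-j}2^{-J-2}-o(1)\ge\frac12$ for all $i>j$. This proves claim 2.

Since $x_0\le\frac14$, row $1+$ has slack at least $\frac12-o(1)$, so $b_1=-1$. Then (11) and positivity place $x_1,\dots,x_J$ in $[0,1]$ up to $o(1)$. The same holds for $x'$. Finally, (11) gives $|x_J'-x_J|=2^J|x_0'-x_0|+o(1)$, which proves claim 3. ∎

At a regular point, let $*$ be a secondary row of least slack. Put $v_0=1$, $v_j=2b_jv_{j-1}$ and $\kappa=\nabla\psi_*^Tv$. Then $v$ is orthogonal to the gradients of the main rows, and $1\le|\kappa|\le2^{J+1}$.

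For a solution of (2), let $Z$ be the largest of $|\Delta s_i|$ and $|\Delta y_i|$ over the light rows. Let $\|\hat h\|$ be the largest $|\hat h_i|$ over the light rows. Define the *force*
$$f=\sum_ra_ry_r\Big(\frac{h_r}{w_r}+\frac{\varrho}{s_r}\Big).$$
For the predictor we write $Z^a$ and $f^a$, and there $h_r/w_r=-1$. For the final direction, with $u_r^a=-\Delta s_r^a/s_r$,
$$h_r/w_r=\sigma\mu/w_r-1+u_r^a(u_r^a-1). \tag{12}$$

**Lemma 6.** *Consider (2) at a regular point, with all $|h_r|\le U^{10}$. Suppose that either $D\asymp1$, or $D\le1$ and $y_0\ge\frac12$. Then*
$$Z\lesssim|f|+\|\hat h\|+\nu .$$
*If moreover $\|\hat h\|+\nu\le U^{-\varepsilon}f$, then $\kappa\chi_*<0$.*

*Proof.* The direction satisfies the linear part of (8), with $\Delta\theta=-\theta$. Also $\Delta y_r=(h_r-y_r\Delta s_r)/s_r$. So, up to errors $O(\nu(1+Z))$,
$$\begin{gathered}
\Delta s_i=\nabla\psi_i^T\Delta x\ \ (i\text{ core}),\qquad \Delta s_r=a_r\Delta x_0-\varrho,\qquad \Delta s_E=\Delta y_F=0,\\
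\sum_{i\text{ core}}\Delta y_i\nabla\psi_i+\Delta W\,\nabla\psi_0=0,\qquad \Delta W=f-D\Delta x_0 .
\end{gathered} \tag{13}$$

Put $\mathcal E=\|\hat h\|+\nu+U^{-\varepsilon}Z$. The main rows and $F$ have $1-\lambda\lesssim U^{-\varepsilon}$, so (10) gives $\Delta s\lesssim\mathcal E$ for them. Row $E$ and the secondary rows other than $*$ have $\lambda\lesssim U^{-\varepsilon}$, so $\Delta y\lesssim\mathcal E$ for them.

The main rows now give $\Delta x=v\Delta x_0+\tilde O(\mathcal E)$, and hence $\Delta s_*=\kappa\Delta x_0+\tilde O(\mathcal E)$. Multiplying the dual equation in (13) by $v$ gives $\Delta W=-\kappa\Delta y_*+\tilde O(\mathcal E)$. Using (10) for row $*$, we obtain
$$f=-\frac{\chi_*}{\kappa}\big(\kappa^2\lambda_*+D(1-\lambda_*)\big)+\tilde O(\mathcal E). \tag{14}$$
The bracket is $\asymp1$. This is clear if $D\asymp1$. If $y_0\ge\frac12$, then $*$ is row $0$ and $\lambda_*\ge\frac12$.

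Hence $\chi_*$, $\Delta s_*$, $\Delta y_*$, $\Delta x$ and all core $\Delta s_i$ are $\lesssim|f|+\mathcal E$. So are the main $\Delta y_i$, by back substitution in (13) from level $J$. Thus $Z\lesssim|f|+\mathcal E$, and the term $U^{-\varepsilon}Z$ can be absorbed on the left. Under the extra hypothesis $\mathcal E\lesssim U^{-\varepsilon}f$, and (14) gives the sign. ∎

### 3.3 The first $T$ iterations

In this phase the driver multipliers grow while the light variables barely move.

**Lemma 7.** *After $T$ iterations, the light variables are within $\tilde O(U^{-\varepsilon})$ of $(\bar s,\bar y)$, and the light products are $\lesssim U^{-2\varepsilon}$. Moreover, for some $Y\asymp S$,*
$$s_r=rS+o(1),\qquad a_ry_r=A_rY+o(1),\qquad \theta=\tfrac13+o(1).$$

*Proof.* We show by induction that each step $k<T$ satisfies
$$Z^a\lesssim S/U,\qquad Z\lesssim S/t_k,\qquad s_1^+=cs_1 . \tag{15}$$
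Part 1 derives the third assertion from the first two. Part 2 draws consequences from the completed steps. Part 3 uses them to prove the first two assertions for the next step.

*Part 1: the step length.* Assume (15) for the earlier steps, and its first two bounds for step $k$. The computation below shows that step $i$ has length $O(t_i/U)$. So the light variables and $x_0$ have moved by $\tilde O(S/U)$ in total. By (9),
$$s_1=St_k(1+O(\nu)),\qquad s_r=s_1+(r-1)S+\tilde O(S/U),\qquad \varrho=s_1+SU/2+o(1). \tag{16}$$

Put $u=1+c^{-k}/2$ and $\eta_r=\eta_{r,k}$. By (13) and (16), each of $\varrho/s_r$, $u_r^a$ and $-\Delta s_r/s_r$ equals $u\eta_r(1+\tilde O(1/U))$. The step length that multiplies $s_1$ by $c$ is therefore
$$\alpha=(\gamma/u)\big(1+\tilde O(1/U)\big)\le\tfrac23\gamma+o(1).$$
By (12), this step multiplies $y_r$ by
$$G_r=1-\alpha+\gamma u\eta_r^2\big(1+\tilde O(1/U)\big)+\alpha\sigma\mu/w_r>c . \tag{17}$$

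For $r\ge2$ we have $s_r^+-cs_r=\gamma(r-1)S+o(1)>0$. Light rows have $s+y\ge\frac12$ and $\zeta=o(1)$. By Lemma 4, their ratios are at least $1-\frac56\gamma-o(1)>c$. So $s_1$ determines the step, as claimed.

*Part 2: the products.* Let $w_{\max}$ be the largest product. For a light row, (10) applied to the predictor gives $|\Delta s^a|\le2s$ and $|\Delta y^a|\le2y$. Together with Lemma 4, this yields
$$|h|\le6w_{\max},\qquad w^+\le w+12\alpha w_{\max}. \tag{18}$$

At $k=0$, rows $E$ and $F$ have products $\nu(1+o(1))$, and all other products are $\lesssim\nu^2$. The predictor step has length at most $\frac23+o(1)$. By (10), row $E$ retains at least a fraction $\frac13-o(1)$ of its product, so $\sigma=\Theta(1)$. The initial $y_r$ are equal. So at $k=1$, (17) gives $w_1=\Theta(\nu/J)$ and $y_r/y_1=1+\tilde O(1/U)$.

For $k\ge1$ put $R_k=w_{\max}/w_1$ and $q_{r,k}=y_r/(\pi_{r,k}y_1)$. While all $q_{r,k}$ lie in $[\frac12,2]$, the driver products are within constant factors of each other. Then (17) and (18) give $R_1=O(J)$ and $R_{k+1}\le O(1)+O(c^k)R_k$. Hence $R_k=O(J)$.

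Next, $w_1/w_r-\eta_r^2=O(1/t_k+|q_{r,k}-1|)+\tilde O(1/U)$ and $ut_k\ge U/2$. Comparing $G_r$ with $\eta_r^2G_1$ in (17) yields
$$|q_{r,k+1}-1|\le\big(1+O(Jc^{2k})\big)|q_{r,k}-1|+\tilde O(1/U).$$
The product of the growth factors is $2^{O(J)}$. So the $q_{r,k}$ do stay in $[\frac12,2]$, and
$$y_r=\pi_{r,k}\,y_1\big(1+\tilde O(1/U)\big). \tag{19}$$

Finally, $G_1/(\gamma c^{-k}/2)$ lies between $1$ and $1+O(Jc^k)$, up to $\tilde O(1/U)$. By the definition of $\nu$, at iteration $k\ge1$,
$$w_{\max}\asymp w_1\asymp S^2\Big/\prod_{i=k}^{T-1}\frac{\gamma c^{1-i}}2 . \tag{20}$$
Thus $w_{\max}\lesssim S^2/U^2$ for $k\le T-2$, and $w_{\max}\lesssim S^2/U$ for $k=T-1$. Step $T-1$ has length $O(1/U)$. By (18), the light products stay $\lesssim S^2/U^2$ up to and including iteration $T$.

*Part 3: the next directions.* Assume (15) for the steps before $k<T$. By Parts 1 and 2, the point is regular, $D\le1$ and $y_0\ge\frac12$. So Lemma 6 applies.

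If $k\le T-2$, then $y_r\lesssim S/(U^2t_k)$ and $u=O(U/t_k)$. So $f^a\lesssim S/U$, and Lemma 6 gives $Z^a\lesssim S/U$. This bound suffices for the estimate of $u_r^a$ in Part 1 and for the estimate of $h$ in (18). It follows that $f\lesssim S/t_k$ and $\|\hat h\|\lesssim S/t_k$. Hence $Z\lesssim S/t_k$.

If $k=T-1$, then $y_1\lesssim S/U$, and (19) gives $a_ry_r=A_r\eta_r^{-2}y_1(1+\tilde O(1/U))$. Since $1/\eta_r=1+c(r-1)$ is affine in $r$, (4) gives
$$f^a=y_1u\Big(\sum_rA_r/\eta_r+\tilde O(1/U)\Big)\lesssim S/U .$$
So $Z^a\lesssim S/U$. Then (12) and (4) give
$$f=y_1u^2\Big(\sum_rA_r+\tilde O(1/U)\Big)\lesssim S .$$
Also $\|\hat h\|\lesssim S^2/U\le S$, so $Z\lesssim S$, as required.

The hidden constants in (15) do not grow with $k$. For $k\le T-2$, those of the earlier steps enter (16) and (20) only through relative errors smaller than $1/T$. The precise estimate (19) is used in the induction only at the last step.

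The lemma now follows from (16), (19) and (20) at $k=T$, with $Y=y_1$. ∎

### 3.4 The exponential phase

**Theorem 2.** *Let $\gamma\in(0,1)$ be rational and let $J$ be sufficiently large. The linear program $\mathcal P_J$ has $4J+14$ constraints and encoding length polynomial in $J$, and it and its dual are strictly feasible. Run Mehrotra's algorithm on $\mathcal P_J$ from Mehrotra's starting point with step fraction $\gamma$. Then*
$$\|r_P^k\|>\tfrac14\|r_P^0\|>0\quad\text{and}\quad\|r_D^k\|>\tfrac14\|r_D^0\|>0\qquad\text{for all }k\le2^{J-4}.$$

*Proof.* On the base block the initial residuals are $\delta e$ and $\delta M^Te$. The latter is nonzero because the nonzero entries of the $z$-column have one sign. So it suffices to show that $\theta>\frac14$.

We prove by induction that each of the $2^{J-4}$ steps following iteration $T$ has these properties:

1. $\alpha\le U^{-3+2\varepsilon}$, and every $s_i$ and $y_i$ changes by at most $U^{\varepsilon/2}$;
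2. $|x_0^+-x_0|\le2^{1-J}$;
3. every light product increases by at most $U^{-2\varepsilon}$;
4. every light row has $s^++y^+\ge U^{-1+10\varepsilon}$.

These statements contain no hidden constants, so all estimates below are uniform over the steps.

Assume the properties for the earlier steps. By Lemma 7, the current point is regular, and every light row has $s+y\ge U^{-1+10\varepsilon}$. Moreover,
$$s_r=rS+O(U^\varepsilon),\qquad a_ry_r=A_rY+O(U^\varepsilon),\qquad \theta=\tfrac13+o(1). \tag{21}$$
In particular $\varrho=(\frac12+o(1))SU$ and $D\asymp1$.

*The directions.* By (4) and (21), the leading terms of $f^a$ cancel, and $f^a\lesssim U^{1+\varepsilon}$. Lemma 6 gives $Z^a\lesssim U^{1+\varepsilon}$. Hence $u_r^a=(1+o(1))U/(2r)$.

The predictor step has length at most $1/u_1^a$. In that step $s_4$ retains at least a fraction $\frac34-o(1)$ of its value, and $y_4$ increases. Since $w_4$ is a constant fraction of $s^Ty$, we get $\sigma=\Theta(1)$ and $\sigma\mu\asymp S^2$.

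So for the final direction, the light rows have $h\lesssim U^{2+2\varepsilon}$, and $\|\hat h\|\lesssim U^{3-8\varepsilon}$. By (12) and (4),
$$f=(1+o(1))\,YU^2/16\asymp U^{3-\varepsilon}.$$
Lemma 6 gives $Z\lesssim U^{3-\varepsilon}$ and $\kappa\chi_*<0$. By (12) and (13), the driver components of the direction are also $\lesssim U^{3-\varepsilon}$.

*Properties 1–3.* Let $\alpha'=\min\{\alpha,U^{-3+2\varepsilon}\}$, and let primes denote the point reached with step length $\alpha'$. This point is bounded. Every main row satisfies
$$ys'\le2w+\alpha'h\lesssim U^{-\varepsilon}.$$
Lemma 5 therefore gives $|x_0'-x_0|\le2^{1-J}$ and $W'\le2\cdot6^J$.

At iteration $T$ we have $W=o(1)$. Each later step had $f>0$, so by (13) it lowered $W$ by at most $\tilde O(1)$. Thus $W\ge-\tilde O(1)$, and
$$\alpha'f=W'-W+D(x_0'-x_0)+o(1)\lesssim1 .$$
So $\alpha'\lesssim U^{-3+\varepsilon}$, which forces $\alpha'=\alpha$. All $s_i$ and $y_i$ then change by $\tilde O(1)$. This proves properties 1 and 2.

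By Lemma 4, a light product increases by at most $\alpha|h|+2\alpha^2\|\hat h\|Z\lesssim U^{-7\varepsilon}$. This proves property 3.

*Property 4.* Call the step *long* if $\alpha\ge U^{-3}$, and *short* otherwise. After a long step, Lemma 4 gives
$$w^+\gtrsim U^{-3}S^2\ge U^{-1-2\varepsilon} \tag{22}$$
for every light row. Property 4 follows, since $s^++y^+\ge\sqrt{w^+}$ and $11\varepsilon<\frac12$.

In a short step every variable changes by $\tilde O(U^{-\varepsilon})$, yet some variable is multiplied by $c$. It cannot be a driver variable, so it belongs to a light row. By Lemma 4 this row has $|\zeta|\ge\gamma/2$. Hence it has
$$s+y\le2\alpha|\chi|/\gamma\lesssim U^{-\varepsilon}.$$
All light rows other than $*$ have $s+y\ge2^{-J-2}$. So the row in question is $*$, and property 4 holds for all the others. This also shows that the step taken from iteration $T$ is long.

Consider the maximal run of consecutive short steps that ends with the current one. At the start of each of these steps, $s_*$ and all secondary multipliers are $\tilde O(U^{-\varepsilon})$, and the main multipliers are at least $\frac15$. Consecutive iterates differ by $\tilde O(U^{-\varepsilon})$. So the main rows are the same throughout the run, and by Lemma 5 so is the row $*$. Thus $\kappa$ is constant, and $\chi_*$ keeps its sign.

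Suppose $\chi_*>0$; otherwise exchange $s$ and $y$ in what follows. For row $*$ put $\Pi=y\,s^c$ and $\rho=\min\{\zeta+2\alpha,\gamma\}>0$. Then $s^+/s\ge1-\rho$, and by concavity
$$(1-\rho)^{-c}\le1+\frac{c\rho}{1-\rho}\le1+\rho .$$
With Lemma 4 this gives
$$\frac{\Pi^+}{\Pi}\ge\frac{1+\zeta-2\alpha}{1+\zeta+2\alpha}\ge1-4U^{-3}.$$

The run begins just after a long step, with $s_*\le1$. So initially $\Pi\ge w_*\gtrsim U^{-1-2\varepsilon}$ by (22). Over at most $2^{J-4}$ steps, $\Pi$ loses at most a factor of two. Therefore
$$(s_*^++y_*^+)^{1+c}\ge\Pi^+\gtrsim U^{-1-2\varepsilon}.$$
Since $\varepsilon=c/25$, we have $1+2\varepsilon<(1+c)(1-10\varepsilon)$, and property 4 follows.

The induction is complete, and property 1 shows that $\theta\ge\frac13-o(1)$ throughout. ∎

## 4 Final remarks

Reducing infeasibility and complementarity at the same rate keeps the multipliers bounded [7, 13], but it does not give a polynomial method from the usual starting points. By Theorem 1, neither does any other choice of rates that keeps complementarity moderate. By Theorem 2, the growth in complementarity produced by Mehrotra's corrector does not repair this. The homogeneous algorithm [21] solves both families in polynomially many iterations, so in the worst case it is exponentially faster than these methods.

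Both theorems concern exact arithmetic, without presolve or rescaling. The instance of Theorem 1 has small integer data, and the bound holds at constant accuracy. The instance of Theorem 2 is very badly scaled: its initial residual is tiny relative to its data, so a floating-point code with a fixed relative tolerance would stop early. That instance also depends on $\gamma$, and the proof does not cover adaptive step fractions such as the heuristic in [11]. Whether Mehrotra's algorithm always converges from its own starting point is not decided here.
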